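\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=6in,textheight=8.5in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\ra}{\rightarrow}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\last}{\mathsf{last}}
\newcommand{\hgt}{\mathsf{h}}

\begin{document}

\title[Finite convergent rewriting systems for $F$ and $T$]
{Finite convergent rewriting systems for Thompson's groups~$F$ and~$T$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Corwin, Golan, Hermiller, Johnson and \v{S}uni\'c proved that Thompson's group
$F$ is autostackable, leaving open whether $F$ has a finite, or even a regular,
convergent rewriting system. We give a convergent rewriting system for $F$ with
twelve rules over the standard generators. We also give explicit finite
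convergent rewriting systems for all of the Brown--Thompson groups $F_n$ and
for Thompson's simple group $T$.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{sec:intro}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

{\em Thompson's group $F$} consists of the increasing piecewise linear
homeomorphisms of $[0,1]$ with dyadic breakpoints and with slopes that are
powers of $2$. In the standard generators $x=x_0$ and $y=x_1$ it is presented by
\[
F=\langle x,y \mid [y,xyx^{-2}],\ [y,x^{2}yx^{-3}] \rangle .
\]
The analogous group of homeomorphisms of the circle is the infinite simple group
$T$, and replacing $2$ by an integer $n\ge 2$ in the definition of $F$ gives
the {\em Brown--Thompson group} $F_n$; see~\cite{brown,cfp}.

The word problem for $F$ is solvable, and Guba~\cite{guba} shows that the Dehn
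function is quadratic. Two questions about the form that a solution can take
have been asked for many years (see~\cite{thomp,cghjs}): whether $F$ is
automatic, and whether $F$ has a finite convergent rewriting system. A recent
preprint~\cite{notauto} answers the first in the negative. This paper answers
the second.

A {\em convergent} (or {\em complete}) {\em rewriting system} for a group $G$,
over a finite monoid generating set $A$, is a set of rules $\ell\ra\ell'$, with
$\ell,\ell'\in A^*$ equal in $G$, such that the rewritings
$p\ell s\ra p\ell's$ (for all $p,s\in A^*$) satisfy:
\begin{itemize}
\item (termination) every sequence of successive rewritings is finite, and
\item (confluence) distinct irreducible words represent distinct elements of $G$.
\end{itemize}
The rules then present $G$ as a monoid, and the irreducible words are normal
forms. A group with a finite convergent rewriting system has type
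$FP_\infty$ (see~\cite{brownrs}). This is no obstruction for $F$, $F_n$ or $T$,
by work of Brown and Geoghegan~\cite{browng} and Brown~\cite{brown}. We refer
to Gray and Linton~\cite{gl} for a current account of the groups known to have
such systems, and for the fact that existence can depend on the generating set.

The rewriting systems previously found for $F$ are infinite. Guba and
Sapir~\cite{GuSa} give a convergent system over $\{x^{\pm1},y^{\pm1}\}$
consisting of the free reductions and the rules
\begin{equation}\label{e:gs}
y^\epsilon x^ky \ra x^kyx^{-k-1}y^{\epsilon}x^{k+1},\qquad
y^\epsilon x^{k+1}y^{-1} \ra x^{k+1}y^{-1}x^{-k}y^{\epsilon}x^k
\end{equation}
for $\epsilon=\pm1$ and all $k\ge1$. Its normal forms are a regular language,
but its set of rules is not. Burillo and Guba~\cite{bugu} extend these normal
forms to $F_n$. Cleary, Hermiller, Stein and Taback~\cite{chst} obtain a bounded
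convergent prefix-rewriting system for $F$; that is, a system in which only
subwords of bounded length are replaced, but permission to replace one depends
on the entire preceding prefix. The closest earlier result is due to Corwin,
Golan, Hermiller, Johnson and \v{S}uni\'c~\cite{cghjs}, who show that the
conditions on the prefix can be taken to be regular, so that $F$ is
{\em autostackable}. Every group with a finite convergent rewriting system is
autostackable~\cite{bhh}.

Our main result removes the conditions on the prefix altogether.

\begin{thm}\label{thm:F}
Thompson's group $F$ has a finite convergent rewriting system. Moreover, one
such system over $A=\{x^{\pm1},y^{\pm1}\}$ consists of the twelve rules
\begin{align*}
aa^{-1} &\ra \lambda,\\
y^\epsilon x^2 &\ra x^2y^{-1}x^{-1}\,y^\epsilon\,xy,\\
y^\epsilon xyx^{-1} &\ra xyx^{-2}\,y^\epsilon\,x,\\
y^\epsilon xy^2 &\ra xy^2x^{-1}y^{-1}x^{-1}\,y^\epsilon\,xyx,\\
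y^\epsilon xyxy^{-1} &\ra xyxy^{-2}x^{-1}\,y^\epsilon\,xy,
\end{align*}
where $a\in A$, $\epsilon\in\{1,-1\}$, and $\lambda$ is the empty word.
\end{thm}

The left hand sides have length at most $5$ and the right hand sides have length
at most $10$, which are the same bounds as in~\cite{cghjs}. Over these
generators some rule has to increase length: a finite convergent system with no
such rule makes the Cayley graph almost convex~\cite{hm}, and this Cayley graph
of $F$ is not almost convex~\cite{ct}.

Theorem~\ref{thm:F} is the case $n=2$ of a construction for all $n$, whose rules
are listed in Section~\ref{sec:nf}.

\begin{thm}\label{thm:Fn}
For every $n\ge2$, the group $F_n$ has a finite convergent rewriting system over
its standard generating set $\{x_0^{\pm1},\dots,x_{n-1}^{\pm1}\}$.
\end{thm}

One more generator and seven more rules give a system for $T$.

\begin{thm}\label{thm:T}
Thompson's group $T$ has a finite convergent rewriting system. Moreover, if
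$r\in T$ is the half turn of the circle, then one such system over
$\{x^{\pm1},y^{\pm1},r\}$ consists of the rules of Theorem~\ref{thm:F} together
with the following, where $\epsilon\in\{1,-1\}$:
\begin{align}
r^2&\ra\lambda, \tag{T1}\\
x^{-1}r&\ra rxrx, \tag{T2}\\
xrxr&\ra rx^{-1}, \tag{T3}\\
y^\epsilon r&\ra r\,(x^2y^{-1}x^{-1})^\epsilon, \tag{T4}\\
y^\epsilon xr&\ra xr\,(xy^2x^{-1}y^{-1}xy^{-1}x^{-1})^\epsilon. \tag{T5}
\end{align}
\end{thm}

In particular, $T$ and all of the groups $F_n$ are autostackable. We have not
been able to decide whether Thompson's group $V$ has a finite convergent
rewriting system.

The system of~\cite{cghjs} keeps the Guba--Sapir normal forms, and no finite
system can do so, since every left hand side in~\eqref{e:gs} is a minimal
forbidden subword. We change the normal forms by using the alternating word
$xyxy\cdots$ of length $k$ in place of a final power $x^k$. Termination is
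proved by weighting each letter of a word with a point of the real line and
comparing the resulting strings in a wreath product order. Labeling letters by
their values in a model before applying such an order is the idea of Zantema's
semantic labeling~\cite{zantema}.

Section~\ref{sec:background} collects what we need about orders on words, the
action of $F_n$ on the line, and the Guba--Sapir normal forms. In
Section~\ref{sec:nf} we define the rules for $F_n$ and prove that the
irreducible words represent distinct elements. The weights are defined in
Section~\ref{sec:order} and illustrated for $F$ in Section~\ref{sec:interlude}.
Theorems~\ref{thm:F} and~\ref{thm:Fn} are proved in Section~\ref{sec:proof}, and
Theorem~\ref{thm:T} in Section~\ref{sec:T}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Background and notation}\label{sec:background}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

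Fix $n\ge2$ and put $d:=n-1$. We use the standard presentation~\cite{brown}
\[
F_n=\langle x_0,x_1,x_2,\ldots\mid x_p^{-1}x_qx_p=x_{q+d}\ \text{ for } p<q\rangle ,
\]
so that $F_2=F$. Write $x:=x_0$, $y_i:=x_i$ for $1\le i\le d$, and $y:=y_1$, and
let $A:=\{x^{\pm1},y_1^{\pm1},\dots,y_d^{\pm1}\}$. The letters $y_i^{\pm1}$ are
called {\em $y$-letters}. In Sections~\ref{sec:background}--\ref{sec:proof} the
indices $i,j$ lie in $\{1,\dots,d\}$; a reader interested only in $F$ may set
$d=i=j=1$. The exponents $\epsilon,\delta,\eta$ lie in $\{1,-1\}$. For a word
$w$, we write $w^{-1}$ for its formal inverse and $\sigma(w)$ for the sum of the
exponents of all of its letters. We use the same symbol for a word and for the
element it represents.

\subsection{The wreath product order}\label{subsec:wreath}

The following order is standard~\cite{dershowitz,sims}. Let $S$ be a finite
totally ordered set. The order $\prec$ on $S^*$ is defined by induction on
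$|S|$, there being nothing to define if $S$ is empty. If $m=\max S$, write each
word as $U_0mU_1m\cdots mU_k$ with $U_0,\dots,U_k\in(S\setminus\{m\})^*$, and
compare two words by comparing their tuples $(k,U_k,U_{k-1},\dots,U_0)$
lexicographically. Induction on $|S|$ shows that $\prec$ is a well-order with
the following properties.
\begin{itemize}
\item[(O1)] If $U'\prec U$, then $PU'P'\prec PUP'$ for all $P,P'\in S^*$.
\item[(O2)] If some letter of $U$ exceeds every letter of $U'$, then $U'\prec U$.
\item[(O3)] If $V'\prec V$ and $m\in S$ exceeds every letter of $V$, $V'$ and
$V''$, then $V''mV'\prec mV$.
\end{itemize}
By (O1) and (O2), deleting a letter makes a word smaller.

\subsection{The action on the line}\label{subsec:action}

For $k\in\Z$ put $z_{i+kd}:=x^{-k}y_ix^k$. This defines $z_p$ for every
$p\in\Z$, and $z_p=x_p$ when $p\ge1$. Conjugating the defining relations by
powers of $x$ gives
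\begin{align}
z_q^\epsilon x^\delta&=x^\delta z_{q+\delta d}^\epsilon,\label{e:shift}\\
z_q^\epsilon z_p^\delta&=z_p^\delta z_{q+\delta d}^\epsilon
\qquad\text{if } p<\min\{q,\,q+\delta d\}.\label{e:swap}
\end{align}
The group $F_n$ acts on $\R$ on the left, by increasing homeomorphisms, with
\[
x(t)=t-d,\qquad
z_p(t)=\begin{cases}
t & \text{if } t\le p-1,\\
p-1+(t-p+1)/n & \text{if } p-1\le t\le p+d,\\
t-d & \text{if } t\ge p+d.
\end{cases}
\]
Indeed, if $p<q$ then $z_q$ is supported in $[p,\infty)$, where $z_p^{-1}$ is
translation by $d$, and so the relations hold. For $n=2$ this is the action
underlying the forest diagrams of Belk and Brown~\cite{belkbrown}.

\subsection{The Guba--Sapir normal forms}\label{subsec:gs}

Call a word in the letters $z_p^{\pm1}$ {\em sorted} if it is freely reduced and
has no subword $z_q^\epsilon z_p^\delta$ with $p<\min\{q,q+\delta d\}$. Adding a
constant to all subscripts preserves this property, and a two-letter word with
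strictly increasing subscripts is sorted. The next lemma is a version of the
normal form theorems of~\cite{GuSa,bugu}; we include the short proof.

\begin{lem}\label{lem:sorted}
Each $g\in F_n$ can be written uniquely as $x^su$ with $s\in\Z$ and $u$ sorted.
\end{lem}

\begin{proof}
Consider the free reductions together with the relations~\eqref{e:swap}, read as
rules from left to right. Each of the latter preserves the length and the least
subscript of a word, and lowers its sequence of subscripts lexicographically.
Hence this system terminates.

If two rules~\eqref{e:swap} overlap in $z_r^\eta z_q^\epsilon z_p^\delta$, both
results rewrite to
$z_p^\delta z_{q+\delta d}^\epsilon z_{r+(\delta+\epsilon)d}^\eta$. If such a
rule overlaps a free reduction in $z_q^{-\epsilon}z_q^\epsilon z_p^\delta$ or in
$z_q^\epsilon z_p^\delta z_p^{-\delta}$, both results rewrite to $z_p^\delta$ or
to $z_q^\epsilon$, respectively. Overlapping free reductions have equal results.
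By Newman's lemma, the sorted words are normal forms for the group $K$ with
generators $z_p$ and relations~\eqref{e:swap}.

Finally, $z_p\mapsto z_{p+d}$ is an automorphism of $K$, and the evident
homomorphisms between $F_n$ and the resulting semidirect product
$\langle x\rangle\ltimes K$ are mutually inverse.
\end{proof}

For $g\notin\langle x\rangle$, let $\last(g)$ be the last letter of the word $u$
in Lemma~\ref{lem:sorted}. For $n=2$, the following is contained in the analysis
of~\cite[Section~3]{cghjs}.

\begin{lem}\label{lem:last}
If $\last(g)=z_q^\epsilon$, then $\last(gx^\delta)=z_{q+\delta d}^\epsilon$, and
$\last(gz_p)=z_{q+d}^\epsilon$ for all $p<q$.
\end{lem}

\begin{proof}
The first assertion follows from~\eqref{e:shift}. For the second, write
$g=x^suz_q^\epsilon$ with $uz_q^\epsilon$ sorted, and use induction on the
length of $u$. Let $u'$ be the sorted word equal to $uz_p$. Since
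$gz_p=x^su'z_{q+d}^\epsilon$, it suffices to show that $u'z_{q+d}^\epsilon$ is
sorted.

If $uz_p$ is sorted, then $u'$ ends in $z_p$, and $p<q+d$. If $u$ ends in
$z_p^{-1}$, then $u$ is the word $u'z_p^{-1}$, so the last letter of $u'$, if
there is one, has subscript at most $p+d<q+d$. Otherwise $u$ ends in a letter
$z_r^\eta$ with $r>p$. By induction $u'$ ends in $z_{r+d}^\eta$, and
$z_{r+d}^\eta z_{q+d}^\epsilon$ is sorted because $z_r^\eta z_q^\epsilon$ is.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The finite rewriting system and its normal forms}\label{sec:nf}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{The rules}\label{subsec:rules}

For $k\ge0$, let $\tau_k$ be the prefix of length $k$ of $xyxyxy\cdots$. For
$k<0$, let $\tau_k:=x^k$. The system $R_n$ consists of the free reductions
$aa^{-1}\ra\lambda$ for $a\in A$, and the rules
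\begin{equation}\label{e:rule}
y_i^\epsilon\,w\ \ra\ w\tau_k^{-1}\,y_i^\epsilon\,\tau_k,\qquad k=\sigma(w),
\end{equation}
for all $i$, all $\epsilon$, and all words $w$ in Table~\ref{t:rules}. When
$n=2$ only types (a)--(d) occur, and $R_2$ is the system of
Theorem~\ref{thm:F}.

\begin{table}[!ht]
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{|c|l|c|c||c|l|c|c|}
\hline
\text{type} & w & \text{range} & k & \text{type} & w & \text{range} & k\\
\hline
\text{(a)} & x^2 & & 2 & \text{(e)} & xy_j & j\ge2 & 2\\
\text{(b)} & xyx^{-1} & & 1 & \text{(f)} & xyy_j^{-1} & j\ge2 & 1\\
\text{(c)} & xyy_j & \text{all } j & 3 & \text{(g)} & y_j & j<i & 1\\
\text{(d)} & xyxy_j^{-1} & \text{all } j & 2 & \text{(h)} & xy_j^{-1} & j<i & 0\\
\hline
\end{array}
\]
\caption{The words $w$ in the rules~\eqref{e:rule}}\label{t:rules}
\end{table}

The {\em base} of an occurrence of a letter in a word is the prefix ending just
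before the letter if its exponent is $1$, and the prefix ending with the letter
if its exponent is $-1$. Call a word {\em $i$-low} if the base $u$ of each of
its letters satisfies $\sigma(u)\ge0$, and the base $u$ of each letter
$y_j^{\pm1}$ also satisfies
\begin{equation}\label{e:low}
j\le i-1+\sigma(u)d .
\end{equation}
Condition~\eqref{e:low} is automatic when $\sigma(u)\ge1$. It follows that every
word in Table~\ref{t:rules} is $i$-low, and that for $k\ge0$ the word $\tau_k$
is $i$-low for every $i$. Prefixes of $i$-low words are $i$-low.

\begin{lem}\label{lem:low}
If $w$ is $i$-low and $k=\sigma(w)$, then $y_i^\epsilon w=wz_{i+kd}^\epsilon$ in
$F_n$, and $w(t+kd)=t$ for all $t\ge i-1$.
\end{lem}

\begin{proof}
Use induction on the length of $w$. For the first assertion, \eqref{e:low} is
exactly the hypothesis needed to apply~\eqref{e:swap} at a letter $y_j^{\pm1}$,
and~\eqref{e:shift} applies at the letters $x^{\pm1}$. For the second, it is
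enough to see that the last letter $a^\delta$ of $w$, where
$a\in\{x,y_1,\dots,y_d\}$, sends $t+kd$ to $t+(k-\delta)d$. This is clear for
$a=x$. For $a=y_j$, condition~\eqref{e:low} gives $t+kd\ge j+d$ if $\delta=1$,
and $t+kd\ge j$ if $\delta=-1$, as required.
\end{proof}

Applying the lemma to both $w$ and $\tau_k$, we see that in each
rule~\eqref{e:rule}
\begin{equation}\label{e:c}
c:=w\tau_k^{-1}\ \text{ commutes with $y_i$ and fixes $[i-1,\infty)$ pointwise.}
\end{equation}
In particular, all of the rules of $R_n$ hold in $F_n$.

\subsection{The irreducible words}\label{subsec:irr}

\begin{lem}\label{lem:suffix}
Every $R_n$-irreducible word $v$ that contains a $y$-letter has a suffix
$y_i^\epsilon\tau_k$, with $k\in\Z$, such that $\last(v)=z_{i+kd}^\epsilon$. In
particular, $v$ does not represent an element of $\langle x\rangle$.
\end{lem}

\begin{proof}
By type (a), no $y$-letter of $v$ is followed by $x^2$. Let $b$ be the first
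$y$-letter of $v$ that is immediately followed by $xy$, or the last $y$-letter
of $v$ if there is no such letter. Write $v=v'bv''$.

We first show that $v''=\tau_k$ for some $k$. If $b$ is the last $y$-letter,
then $v''=x^k=\tau_k$ with $k\le1$. Otherwise $v''$ begins with $xy$. Types (b),
(c), (f) and the free reductions show that the only letter that can follow $bxy$
is $x$. Type (d), types (a) and (e) applied at the displayed $y$, and the free
reductions show that the only letter that can follow $bxyx$ is $y$. In that case
the displayed $y$ is itself followed by $xy$, and we repeat the argument with it
in place of $b$. Thus $v''=\tau_k$.

Next, move all letters $x^{\pm1}$ of $v'b$ to the left using~\eqref{e:shift}. We
claim that the resulting word in the $z_p^{\pm1}$ is sorted. Two consecutive
$y$-letters of $v'b$ bound a subword $y_i^\epsilon x^ly_j^\delta$ with $l\le1$,
and they become $z_{i+ld}^\epsilon z_j^\delta$, up to a common shift of the
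subscripts. These letters do not cancel, since $v$ is freely reduced. So the
pair is sorted unless $j<i+\min\{l,l+\delta\}d$. As $l\le1$, this inequality
holds only for the subwords
\[
y_i^\epsilon xy_j,\qquad y_i^\epsilon y_j\ \ (j<i),\qquad
y_i^\epsilon xy_j^{-1}\ \ (j<i).
\]
The first is excluded by type (e) and the choice of $b$, and the others by types
(g) and (h). This proves the claim.

Now write $b=y_i^\epsilon$. By the claim, $\last(v'b)=z_i^\epsilon$. Append the
letters of $\tau_k$ one at a time. Whenever $y=z_1$ is appended, the current
last letter has subscript at least $i+d>1$. Hence Lemma~\ref{lem:last} applies
at every step, and $\last(v)=z_{i+kd}^\epsilon$.
\end{proof}

\begin{lem}\label{lem:unique}
Distinct $R_n$-irreducible words represent distinct elements of $F_n$.
\end{lem}

\begin{proof}
Suppose that two irreducible words represent $g$. If $g\in\langle x\rangle$,
then by Lemma~\ref{lem:suffix} both are powers of $x$, and so they coincide.
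Otherwise $\last(g)$ determines $i$, $\epsilon$ and $k$ in
Lemma~\ref{lem:suffix}, so the two words have a common suffix
$y_i^\epsilon\tau_k$. Cancel it and use induction on length.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Ordering the paths in the Cayley graph}\label{sec:order}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We attach to each word a finite subset of $\R$ that cannot grow under rewriting,
and then use the points of this set to weight the letters.

\subsection{The marked points of a word}\label{subsec:marked}

Put
\[
Q(x^{-1}):=\{0,1,\dots,d\},\qquad Q(y_i^{-1}):=\{0,1,\dots,i+d\},
\]
and $Q(a):=aQ(a^{-1})$ for $a\in\{x,y_1,\dots,y_d\}$. Explicitly,
\[
Q(x)=\{-d,\dots,-1,0\},\qquad
Q(y_i)=\{0,1,\dots,i\}\cup\{i-\tfrac1n,\dots,i-\tfrac dn\}.
\]
Extend $Q$ to words by $Q(\lambda):=\{0\}$ and $Q(uv):=Q(u)\cup uQ(v)$. We call
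$Q(v)$ the set of {\em marked points} of $v$. It depends on the word $v$, not
only on the element represented, and it satisfies $Q(v)=vQ(v^{-1})$.

\begin{lem}\label{lem:Q}
The following assertions hold.
\begin{enumerate}
\item For every word $v$, the set $Q(v)$ contains all integers from $0$ to
$\max Q(v)$.
\item For $k\ge0$ we have $Q(\tau_k^{-1})\subseteq\{0,1,\dots,kd\}$.
\item If $w$ is $i$-low, then $Q(w)\subseteq(-\infty,i-1]$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) This holds for words of length at most $1$. Let $v=au$ with $a\in A$, and
let $t$ be an integer with $\max Q(a)<t\le\max Q(v)$. To the right of
$\max Q(a)$ the map $a^{-1}$ is an integer translation. So $a^{-1}(t)$ is an
integer with $0\le\max Q(a^{-1})<a^{-1}(t)\le\max Q(u)$, and $t\in aQ(u)$ by
induction.

(2) The case $k=0$ is clear. For $k\ge1$ write
$\tau_k^{-1}=a^{-1}\tau_{k-1}^{-1}$, where either $a=x$, or $a=y$ and $k\ge2$.
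In both cases $\{0,\dots,kd\}$ contains $Q(a^{-1})$ and
$a^{-1}\{0,\dots,(k-1)d\}$, and induction applies.

(3) A letter $a^{\pm1}$ of $w$, with $a\in\{x,y_1,\dots,y_d\}$ and base $u$,
contributes $uQ(a)$ to $Q(w)$. Since $w$ is $i$-low,
$\max Q(a)\le i-1+\sigma(u)d$. By Lemma~\ref{lem:low}, $u$ sends the right hand
side to $i-1$.
\end{proof}

\begin{lem}\label{lem:Qdecr}
If $v\ra v'$ is an $R_n$-rewriting, then $Q(v')\subseteq Q(v)$.
\end{lem}

\begin{proof}
Since the rules hold in $F_n$, it suffices to prove $Q(\ell')\subseteq Q(\ell)$
for each rule $\ell\ra\ell'$. This is clear for free reductions. So let
$\ell=y_i^\epsilon w$ and $\ell'=cy_i^\epsilon\tau_k$, with $c=w\tau_k^{-1}$.

Let $I:=\{0,1,\dots,kd+i-1\}$. By Lemma~\ref{lem:low}, the largest point of $wI$
is $i-1$. As $y_i$ fixes $(-\infty,i-1]$ pointwise, $wI=\ell I$. Since
$i-1\in Q(y_i^\epsilon)\subseteq Q(\ell)=\ell Q(\ell^{-1})$, we have
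$\max I\in Q(\ell^{-1})$. Lemma~\ref{lem:Q}(1) now gives
$I\subseteq Q(\ell^{-1})$; that is,
\[
wI=\ell I\subseteq Q(\ell).
\]
On the other hand,
\[
Q(\ell')=Q(w)\ \cup\ wQ(\tau_k^{-1})\ \cup\ cQ(y_i^\epsilon)\ \cup\ \ell Q(\tau_k^{-1}).
\]
By Lemma~\ref{lem:Q}(3), the first set equals
$y_i^\epsilon Q(w)\subseteq Q(\ell)$. By Lemma~\ref{lem:Q}(2), the second and
fourth lie in $wI$. For the third, let $t\in Q(y_i^\epsilon)$. If $t\ge i-1$,
then $c(t)=t\in Q(\ell)$ by~\eqref{e:c}. Otherwise $t$ is an integer with
$0\le t<i-1$, and since $\tau_k$ is $1$-low, $c(t)=w(t+kd)\in wI$.
\end{proof}

\subsection{The weight sequence of a word}\label{subsec:weight}

For each letter $a$ choose a point $\hgt(a)\in Q(a)$ as follows:
\[
\hgt(x):=0,\qquad \hgt(x^{-1}):=d,\qquad
\hgt(y_i):=i-\tfrac1n,\qquad \hgt(y_i^{-1}):=i+d-1.
\]
Note that $\hgt(a)=a(\hgt(a^{-1}))$ for all $a\in A$, and that
$\hgt(y_i^{\pm1})>i-1\ge0$.

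\begin{defn}[Weight of a letter]
The {\em height} of the displayed occurrence of the letter $a$ in a word $uau'$
is the marked point
\[
t=u(\hgt(a))=ua(\hgt(a^{-1})).
\]
Its {\em weight} is $(t,1)$ if $a=x$, and $(t,0)$ for every other letter,
including $x^{-1}$. Weights are ordered lexicographically. We abbreviate $(t,1)$
to $[t]^+$ and $(t,0)$ to $[t]$.
\end{defn}

\begin{defn}[Weight sequence]
An occurrence of the letter $x$ is {\em silent} if it immediately follows a
$y$-letter. No other occurrences are silent. The {\em weight sequence}
$\omega(v)$ of a word $v$ lists, in order, the weights of the letters of $v$
that are not silent.
\end{defn}

By Lemma~\ref{lem:Qdecr}, every word obtained from $v$ by rewriting has its
weight sequence in $S^*$ for the single finite set $S=Q(v)\times\{0,1\}$. We
compare these sequences using the well-order $\prec$ of
Section~\ref{subsec:wreath}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
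\section{Interlude: Motivation for the rules and the weights}\label{sec:interlude}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

This section, in which $n=2$, is not needed for the proofs. In the spirit
of~\cite{belkbrown}, picture $g\in F$ as the subdivision of $\R$ by the points
of $g\Z$, with a pointer at $g(0)$. Right multiplication by $x$ moves the
pointer one interval to the left. Right multiplication by $y$ splits the
interval just to the right of the pointer, and $y^{-1}$ merges the two intervals
just to its right.

A Guba--Sapir normal form can run to the left, then sweep to the right while
splitting and merging, and then run to the left again. Both runs are spelled by
powers of $x$. Hence $x^ky$ and $yx^k$ are normal forms although $yx^ky$ is not,
and a separate rule is needed for each $k$. We spell the second run by $\tau_k$
instead, so that the two runs can be told apart locally. The extra splits made
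by $\tau_k$ can be compensated for in advance, because $\tau_kx^{-k}$ commutes
with $y$. A related device appears in the flow function of~\cite{cghjs}, where
auxiliary $y$-letters are inserted temporarily to shorten a long power of $x$.

The height of a $y$-letter is the subdivision point that it creates or erases.
In each rule the first letter acts to the right of all the others, so its weight
$m$ is the largest. The rule moves this letter forward in the word, and makes
the sequence after $m$ smaller, as Table~\ref{t:F} shows. What is deposited
before $m$ does not matter, by (O3). Silent letters are needed because, after
the initial $y^\epsilon$, rule (a) turns $xx$ into $xy$ while rule (c) turns
$xyy$ into $xyx$. The letter $x$ has to outweigh $y$ in the first case, and must
not do so in the second.

\begin{table}[!ht]
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{|l|l|l|}
\hline
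\ell & \omega(\ell) & \omega(\ell')\\
\hline
y^\epsilon x^2 & m\,[-1]^+ & [0]^+[-1]^+[-1][0]\ m\,[-1]\\
y^\epsilon xyx^{-1} & m\,[-\frac12][-\frac12] & [0]^+[-\frac12][-\frac12][0]\ m\\
y^\epsilon xy^2 & m\,[-\frac12][-\frac34] &
 [0]^+[-\frac12][-\frac34][-\frac34][-\frac12][0]\ m\,[-\frac12]\\
y^\epsilon xyxy^{-1} & m\,[-\frac12][-1] &
 [0]^+[-\frac12][-1][-\frac12][0]\ m\,[-\frac12]\\
\hline
\end{array}
\]
\caption{Weight sequences for the rules $\ell\ra\ell'$ of Theorem~\ref{thm:F}}
\label{t:F}
\end{table}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The systems for $F$ and $F_n$ are convergent}\label{sec:proof}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{lem}\label{lem:decr}
Let $v\ra v'$ be an $R_n$-rewriting, and let $S$ be a finite set of weights
containing $Q(v)\times\{0,1\}$. Then $\omega(v')\prec\omega(v)$ in $S^*$.
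\end{lem}

\begin{proof}
Let $\ell\ra\ell'$ be the rule applied. Write $v=p\ell es$ and $v'=p\ell'es$,
where $e=x$ if this occurrence of $\ell$ is followed by $x$, and $e=\lambda$
otherwise. Each letter of $p$ or $s$ has the same weight in $v$ and $v'$, and is
silent in both or in neither. Let $U$ and $U'$ be the parts of $\omega(v)$ and
$\omega(v')$ contributed by $\ell e$ and $\ell'e$. By (O1), it suffices to show
that $U'\prec U$.

We use only (O1)--(O3), which depend only on the relative order of the weights
involved. So we may apply an increasing map to all of the heights being
compared. We begin by applying $p^{-1}$.

\medskip
\noindent{\bf Case I.} {\em Suppose that $\ell=aa^{-1}$ and $\ell'=\lambda$.}

If $a=x^{\pm1}$, then neither the letter $x^{-1}$ nor $e$ is silent in $v$, so
$U'$ is obtained from $U$ by deleting at least one letter. If $a$ is a
$y$-letter, then it has positive height, while $e$, if present, has height $0$.
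Then $U'\prec U$ by (O2).

\medskip
\noindent{\bf Case II.} {\em Suppose that $\ell=y_i^\epsilon w$ and
$\ell'=cy_i^\epsilon\tau_k$, with $c=w\tau_k^{-1}$.}

The first letter of $\ell$ has height $\hgt(y_i^\epsilon)>i-1$; let $m$ be its
weight. By~\eqref{e:c}, the displayed letter $y_i^\epsilon$ of $\ell'$ also has
weight $m$. The heights of all other letters of $\ell e$ and $\ell'e$ lie in
\[
Q(w)\ \cup\ y_i^\epsilon Q(w)\ \cup\ cQ(\tau_k)\ \cup\ cy_i^\epsilon Q(\tau_k).
\]
This set is contained in $(-\infty,i-1]$, by Lemma~\ref{lem:Q}(3) and because
$c$ and $y_i$ fix $i-1$. Thus $U=mV$ and $U'=V''mV'$, where $m$ exceeds every
letter of $V$, $V'$ and $V''$. Here $V$ is contributed by $we$ and $V'$ by
$\tau_ke$, each of these words being preceded by a $y$-letter. By (O3), it
remains to show that $V'\prec V$.

Apply $\ell^{-1}$ to the heights. Since $\ell=\ell'$ in $F_n$, a letter $a$ of
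$w$ or $\tau_k$ that is followed within that word by the suffix $u'$ now has
height $(u')^{-1}(\hgt(a^{-1}))$, and $e$ has height $0$. Let $E:=[0]^+$ if
$e=x$, and let $E$ be empty otherwise. Using $\hgt(y^{-1})=d$, $y_j^{-1}(d)=2d$
and $y_j(2d)=d$, we obtain the following.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{|c|l|l|l|l|}
\hline
\text{type} & w & V & \tau_k & V'\\
\hline
\text{(a)} & x^2 & [d]^+E & xy & [d]\\
\text{(b)} & xyx^{-1} & [0][0]E & x & E\\
\text{(c)} & xyy_j & [2d][j+d-1] & xyx & [2d]E\\
\text{(d)} & xyxy_j^{-1} & [d][j-\frac1n] & xy & [d]\\
\text{(e)} & xy_j & [j+d-1] & xy & [d]\\
\text{(f)} & xyy_j^{-1} & [y_j(d)][j-\frac1n] & x & E\\
\text{(g)} & y_j & [j+d-1] & x & E\\
\text{(h)} & xy_j^{-1} & [j-\frac1n] & \lambda & \lambda\\
\hline
\end{array}
\]
In types (b), (d) and (h), $V'$ is obtained from $V$ by deleting letters. In
types (a), (e), (f) and (g), property (O2) applies; recall that $j\ge2$ in type
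(e). In type (c), we have $E\prec[j+d-1]$ by (O2), and (O1) applies. Hence
$V'\prec V$ in every case.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:F} and~\ref{thm:Fn}]
The system $R_n$ is finite, and its rules hold in $F_n$ by~\eqref{e:c}. By
Lemmas~\ref{lem:Qdecr} and~\ref{lem:decr}, an infinite sequence of rewritings
$v_1\ra v_2\ra\cdots$ would give an infinite descending chain in the
well-ordered set $(Q(v_1)\times\{0,1\})^*$. So $R_n$ terminates, and confluence
is Lemma~\ref{lem:unique}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The system for $T$ is convergent}\label{sec:T}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section $n=2$, and $R_T$ is the system of Theorem~\ref{thm:T}.

\subsection{The rules and the irreducible words}

Let $\theta\colon\R\to(0,1)$ be the homeomorphism that is affine between
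consecutive integers, with $\theta(k)=2^{k-1}$ for $k\le0$ and
$\theta(k)=1-2^{-k-1}$ for $k\ge0$. It identifies $\R\cup\{\infty\}$ with the
circle $\R/\Z$, and it carries the action of Section~\ref{subsec:action} to the
standard action of $F$. Thus $F$ is the stabilizer of $\infty$ in $T$
(see~\cite{cfp}). On binary expansions of points of $\R/\Z$, the generators act
by the prefix replacements
\begin{align*}
x&\colon\quad 0\mapsto00,\quad 10\mapsto01,\quad 11\mapsto1;\\
y&\colon\quad 0\mapsto0,\quad 10\mapsto100,\quad 110\mapsto101,\quad 111\mapsto11;\\
r&\colon\quad 0\mapsto1,\quad 1\mapsto0.
\end{align*}
The group $F$ is transitive on the dyadic points other than $\infty$, and $r$
moves $\infty$, so $x$, $y$ and $r$ generate $T$.

The element $xr$ acts by $00\mapsto01\mapsto1\mapsto00$. Hence $r^2=(xr)^3=1$,
which gives (T1)--(T3). Write $x_{\beta}^{\circ}$ for the rescaled copy of $x$
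supported on the interval with binary prefix $\beta$. Composing the maps gives
\[
x_{1}^{\circ}=y,\qquad x_{0}^{\circ}=x^2y^{-1}x^{-1},\qquad
x_{01}^{\circ}=xy^2x^{-1}y^{-1}xy^{-1}x^{-1}.
\]
Since $r$ replaces the prefix $0$ by $1$, and $xr$ replaces $01$ by $1$, rules
(T4) and (T5) hold in $T$ as well.

From now on, points of the circle are written in the coordinate
$\R\cup\{\infty\}$. The involution $r$ interchanges
\begin{equation}\label{e:r}
\infty\leftrightarrow0,\quad -2\leftrightarrow\tfrac12,\quad -1\leftrightarrow1,\quad
-\tfrac34\leftrightarrow\tfrac32,\quad -\tfrac12\leftrightarrow2,\quad
-\tfrac14\leftrightarrow3 .
\end{equation}
It maps $(-\infty,-1)$ onto $(0,1)$, and $(-\infty,0)$ onto $(0,\infty)$.

\begin{lem}\label{lem:Tunique}
Distinct $R_T$-irreducible words represent distinct elements of $T$.
\end{lem}

\begin{proof}
Write an irreducible word as $uf$, where $f\in A^*$ and $u$ is empty or ends in
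$r$. A maximal subword over $A$ that is followed by $r$ is freely reduced, and
does not end in $x^{-1}$, $y^\epsilon$ or $y^\epsilon x$. As it does not contain
$y^\epsilon x^2$, it is a nonnegative power of $x$. Call a word {\em standard}
if it has the form
\[
x^{k_1}rx^{k_2}r\cdots x^{k_m}r,\qquad m\ge1,\quad k_1\ge1,\quad k_2,\dots,k_m\ge2.
\]
By (T1) and (T3), the word $u$ is one of $\lambda$, $r$, $u'$, $ru'$, with $u'$
standard.

We now argue as for continued fractions. Since $r$ maps $(-\infty,-1)$ onto
$(0,1)$, induction on $m$ shows that a standard word $u'$ satisfies
\[
-k_1\le u'(\infty)<-k_1+1,
\]
with equality on the left if and only if $m=1$. So the point $u'(\infty)$
determines $k_1$ and whether $m=1$. Cancelling $x^{k_1}r$ and repeating, we see
that it determines $u'$. For the four forms of $u$ above, $u(\infty)$ is
respectively $\infty$, zero, negative, and positive. Therefore
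$uf(\infty)=u(\infty)$ determines the word $u$. The element represented by $uf$
then determines the word $f$, by Lemma~\ref{lem:unique}.
\end{proof}

\subsection{Termination}

\begin{lem}\label{lem:bounded}
In any sequence of $R_T$-rewritings $v_1\ra v_2\ra\cdots$, rule {\rm(T1)} is used
only finitely often, and the number of letters $r$ in the words is bounded.
\end{lem}

\begin{proof}
Add the point $\infty$ to every set $Q(v)$, put $Q(r):=\{\infty,0\}$, and extend
$Q$ to words over $A\cup\{r\}$ by $Q(uv)=Q(u)\cup uQ(v)$. We claim that no rule
enlarges $Q$. For the rules of $R_2$ this is Lemma~\ref{lem:Qdecr}, and for (T1)
it is clear. Since $xr$ permutes $Q(x)=\{\infty,-1,0\}$, both sides of (T2) have
marked set $\{\infty,0,1\}$, and both sides of (T3) have marked set
$\{\infty,-1,0\}$. For the words $f:=x^2y^{-1}x^{-1}$ and
$f':=xy^2x^{-1}y^{-1}xy^{-1}x^{-1}$, we compute
\begin{align*}
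Q(f)&=\{\infty,-2,-1,0\}, & Q(f^{-1})&=\{\infty,-1,-\tfrac12,0\},\\
Q(f')&=\{\infty,-1,-\tfrac34,-\tfrac12,0\}, &
Q((f')^{-1})&=\{\infty,-1,-\tfrac12,-\tfrac14,0\}.
\end{align*}
Recall that $Q(y)=\{\infty,0,\frac12,1\}$ and $Q(y^{-1})=\{\infty,0,1,2\}$.
By~\eqref{e:r}, both sides of (T4) have marked set $Q(y^\epsilon)$, and both
sides of (T5) have marked set $Q(y^\epsilon)\cup\{-1\}$. This proves the claim.

Given a word $v$ with $m$ letters $r$, let $t_0:=\infty$, and for $1\le j\le m$
let $t_j$ be the image of $\infty$ under the prefix ending at the $j$-th $r$.
These points lie in $Q(v)$, and $t_{j-1}\ne t_j$ because $F$ fixes $\infty$ and
$r$ does not. Let $L(v)$ be the sum of the lengths, measured in $\R/\Z$, of the
positively oriented arcs from $t_{j-1}$ to $t_j$.

The rules of $R_2$, (T4) and (T5) do not change the sequence $(t_j)$. If one of
the other rules is applied after a prefix $g$, its effect on the sequence is
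\begin{align*}
\text{(T1)}&\colon\quad g(\infty),\,g(0),\,g(\infty)\ \longmapsto\ g(\infty);\\
\text{(T2)}&\colon\quad g(\infty),\,g(1)\ \longmapsto\ g(\infty),\,g(0),\,g(1);\\
\text{(T3)}&\colon\quad g(\infty),\,g(-1),\,g(0)\ \longmapsto\ g(\infty),\,g(0).
\end{align*}
So (T1) lowers $L$ by $1$. The triples $(\infty,0,1)$ and $(\infty,-1,0)$ are
positively ordered and $g$ preserves orientation, so (T2) and (T3) preserve $L$.
Hence (T1) is used at most $L(v_1)$ times. Moreover, if $\rho>0$ is the least
distance between two distinct points of $Q(v_1)$, then each word in the sequence
has at most $L(v_1)/\rho$ letters $r$.
\end{proof}

\begin{lem}\label{lem:ends}
There is no infinite sequence of words over $A$ in which each word is obtained
from the previous one by
\begin{enumerate}
\item an $R_2$-rewriting, or
\item replacing a suffix $y^\epsilon x$ by $x$, or
\item deleting the last letter.
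\end{enumerate}
\end{lem}

\begin{proof}
None of the operations enlarges $Q$; for (2), this holds because $y$ fixes
$Q(x)$ pointwise. So all of the weight sequences lie in a single well-ordered
set $S^*$. Operation (1) lowers $\omega$ by Lemma~\ref{lem:decr}. Operation (2)
replaces $py^\epsilon x$ by $px$. The new last letter has height $p(0)$, which
is less than the height of the deleted $y^\epsilon$, so $\omega$ is lowered by
(O1) and (O2). Operation (3) does not raise $\omega$, and it shortens the word.
Hence the pair consisting of $\omega$ and the length decreases lexicographically
at each step.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:T}]
The rules hold in $T$, and confluence is Lemma~\ref{lem:Tunique}. Suppose that
there is an infinite sequence of rewritings. By Lemma~\ref{lem:bounded}, we may
assume that it does not use (T1). Write each word of the sequence as
$w_0rw_1r\cdots rw_m$, with {\em blocks} $w_j\in A^*$.

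The left hand side of every rule other than (T1) begins with a letter of $A$.
Say that a step has {\em index} $j$ if this letter lies in $w_j$. A step of
index $j$ leaves $w_0,\dots,w_{j-1}$ unchanged, and changes $w_j$ by an
operation of Lemma~\ref{lem:ends}: by (1) for a rule of $R_2$, by (2) for (T5),
and by (3) for (T2), (T3) and (T4).

By Lemma~\ref{lem:bounded} the indices are bounded, so there is a least index
$j$ that occurs infinitely often. From some point on, no step has smaller index.
After that point, $w_j$ is changed only by the steps of index $j$, of which
there are infinitely many. This contradicts Lemma~\ref{lem:ends}, and so $R_T$
terminates.
\end{proof}

\end{document}
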